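\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\Gro}{\mathbf{K}}
\newcommand{\An}{\mathrm{An}^{\mathrm{dim}}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Bim}{\mathrm{Bim}}
\newcommand{\Lin}{\mathrm{Lin}}

\begin{document}
\title[The motivic volume of analytic families]{The motivic volume of analytic families, and specialization of bimeromorphic types}
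\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the motivic volume, graded by dimension, from algebraic families to arbitrary proper families of complex spaces, and we find the largest ring in which it can take its values. Bimeromorphic types do not specialize, even in families of K\"ahler manifolds. We determine the failure exactly: they specialize up to the linearization of affine bundles, and no finer equivalence relation does.
\end{abstract}

\maketitle

\section{Introduction}
Nicaise and Shinder \cite{NS} proved that stable birational types specialize in smooth and proper families in characteristic zero, and Kontsevich and Tschinkel \cite{KT} proved the same for birational types. Nicaise and Ottem derived both results from a single ring morphism, the motivic volume on the Grothendieck ring of varieties graded by dimension \cite[Theorems 3.3.2 and 4.1.1]{NO}.

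The purpose of this article is to remove the assumption that the families are algebraic. The literal extension is false. There are smooth families of compact K\"ahler manifolds over a disc that are isomorphic away from the origin and whose special fibers are not bimeromorphic (Example \ref{ex:torus}). The algebraic proofs trivialize affine bundles and torus bundles on a Zariski open subset, and this is impossible on a space with few meromorphic functions. The torus bundles can be built into the formula for the volume. The affine bundles are a real obstruction, and we show that they are the only one.

Given an exact sequence of vector bundles $0\to N\to E\to L\to 0$ on a compact complex manifold, with $L$ of rank one, we call $\PP(N\oplus L)$ a \emph{linearization} of $\PP(E)$. It replaces the affine bundle $\PP(E)\setminus \PP(N)$ by the underlying vector bundle. We write $\approx$ for the equivalence relation generated by linearizations and bimeromorphic maps.

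We construct the motivic volume for all proper families of complex spaces over a disc. It is a morphism of graded rings, with values in the Grothendieck ring of complex spaces modulo linearizations (Theorem \ref{thm:vol}), and no larger quotient can serve as its target (Proposition \ref{prop:optimal}). We deduce that if two smooth and proper families over a disc are bimeromorphic, then their special fibers are equivalent for $\approx$; here no K\"ahler hypothesis is needed (Theorem \ref{thm:disc}). For two families of compact K\"ahler manifolds over any base, the locus where the fibers are equivalent for $\approx$ is locally a countable union of closed analytic subsets (Theorem \ref{thm:spec}). No finer relation has this property (Proposition \ref{prop:finest}), and the K\"ahler hypothesis cannot simply be dropped (Example \ref{ex:hopf}).

On Moishezon manifolds, $\approx$ is bimeromorphic equivalence, so for complex algebraic families we recover the known specialization theorem. We also obtain birationality statements for the algebraic members of a family whose very general member is not algebraic (Corollary \ref{cor:spec}).

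The construction by weak factorization follows the strategy of \cite{NS,KT,NO}. Torus bundles over the strata appear in the nearby fiber of Guibert, Loeser and Merle \cite{GLM}, and normal bundles are also recorded by the equivariant volume of Kresch and Tschinkel \cite{KrT}. Weighting strata by Euler characteristics of polyhedra goes back to Hrushovski and Kazhdan \cite{HK}. In the analytic category, Chen, Rao and Tsai \cite{CRT} proved specialization for locally Moishezon families whose fibers have canonical singularities and non-negative Kodaira dimension. The categorical volume of \cite{HS} goes in a different direction, as does the problem of positive characteristic, where resolution of singularities has recently advanced \cite{PS}. We prove nothing in positive characteristic.

\smallskip
Section \ref{sec:gro} introduces the Grothendieck rings and the relation $\approx$. Section \ref{sec:vol} contains the construction of the volume. In Section \ref{sec:app} we prove the specialization theorems and give the examples.

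\subsection*{Terminology}
Complex spaces are reduced, Hausdorff and second countable. Fibers and fiber products carry their reduced structures. A \emph{subvariety} is an irreducible closed analytic subset, and $X\sim Y$ means that $X$ and $Y$ are bimeromorphic. We write $\PP(E)$ for the bundle of lines in $E$. If $E$ is only a coherent sheaf, we take the closure of this bundle in the projective space of the dual sheaf.

Near compact sets we freely use resolution and principalization \cite{BM}, as well as flattening and Chow's lemma \cite{Hi}. In particular, every modification of a compact space is dominated by a manifold obtained by blowing up smooth centers.

\section{The Grothendieck ring of complex spaces graded by dimension}\label{sec:gro}
\subsection{The graded Grothendieck ring}
A \emph{$\C$-space} is the complement $U$ of a closed analytic subset in a compact complex space, which we call a compactification. Closed subspaces of $U$ are required to have analytic closure. An isomorphism of $\C$-spaces is a biholomorphic map whose graph has analytic closure.

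For $m\geq 1$, let $\Delta_m$ be a disc around $0$ with coordinate $t^{1/m}$; we shrink it whenever convenient. A \emph{$K$-space of level $m$} is the complement, in a space $\cX$ proper over $\Delta_m$, of a closed analytic subset containing the special fiber $\cX_0$. The letter $K$ refers to the field of convergent Puiseux series. The dimension of a $K$-space is that of its fibers. Closed subspaces and isomorphisms over $\Delta_m$ are defined as above. We put $\cX_K=\cX\setminus\cX_0$.

As in \cite{NO}, let $\Gro(\An_\C)$ be the graded ring whose part of degree $d$ is generated by the isomorphism classes $[U]_d$ of $\C$-spaces of dimension at most $d$, subject to
\[
[U]_d=[C]_d+[U\setminus C]_d
\]
for closed subspaces $C\subset U$. The product is $[U]_d[V]_e=[U\times V]_{d+e}$. The same definition applies to $K$-spaces of level $m$, using fiber products. The direct limit of these rings under base change is $\Gro(\An_K)$. In both rings, $\tau$ is the class of the point in degree $1$.

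Let $\Bim$ be the set of bimeromorphic types of irreducible compact complex spaces. Sending $[U]_d$ to the sum of the types of its $d$-dimensional components gives an isomorphism
\begin{equation}\label{eq:bim}
\Gro(\An_\C)/(\tau)\cong\Z[\Bim].
\end{equation}
Indeed, bimeromorphic spaces have isomorphic dense Zariski open subsets, so the inverse is well defined. For the same reason, if $\cX$ and $\cY$ are proper of relative dimension $n$ and bimeromorphic over $\Delta_m$, then $[\cX_K]_n\equiv[\cY_K]_n$ modulo $\tau$.

\subsection{Linearization}
Let $Z$ be a compact complex space with an exact sequence of vector bundles
\begin{equation}\label{eq:ext}
0\to N\to E\to L\to 0,\qquad \operatorname{rk}L=1.
\end{equation}
The differences $[\PP(E)]_d-[\PP(N\oplus L)]_d$ generate a subgroup of $\Gro(\An_\C)$. It is a graded ideal, and we denote the quotient by $\Gro^{\lin}(\An_\C)$.

Let $\approx$ be the equivalence relation on $\Bim$ generated by $\PP(E)\approx\PP(N\oplus L)$ with $Z$ a connected manifold. Let $\Lin$ be the set of its classes.

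\begin{lemma}\label{lem:lin}
For every Zariski open $U\subset Z$, we have $[\PP(E)|_U]_d=[\PP(N\oplus L)|_U]_d$ in $\Gro^{\lin}(\An_\C)$. The defining relations are generated by those where $Z$ is a connected manifold, and
\[
\Gro^{\lin}(\An_\C)/(\tau)\cong\Z[\Lin].
\]
\end{lemma}
\begin{proof}
Let $\delta(U)$ be the difference of the two classes in $\Gro(\An_\C)$. We may assume that $U$ is dense, and then $\delta(U)=\delta(Z)-\delta(Z\setminus U)$ gives the first claim. If $Z'\to Z$ is a resolution that is an isomorphism over a dense open $U$, then
\[
\delta(Z)=\delta(Z')-\delta(Z'\setminus U)+\delta(Z\setminus U).
\]
The second claim follows by induction on $\dim Z$, and the third from \eqref{eq:bim}.
\end{proof}

\begin{lemma}\label{lem:affine}
Let $Z$ be a compactification of a $\C$-space $U$, and let $0\to N\to V\to V'\to 0$ be an exact sequence of vector bundles on $Z$. Let $u$ be a meromorphic section of $V'$ that is holomorphic on $U$, and let $A\subset V|_U$ be the inverse image of $u(U)$. Then $[A]_d=[N|_U]_d$ in $\Gro^{\lin}(\An_\C)$.
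\end{lemma}
\begin{proof}
After blowing up outside $U$, we may assume that $Z\setminus U$ is the support of an effective Cartier divisor $D$. For large $m$, the section $u$ defines a morphism from $L=\cO(-mD)$ to $V'$. Then $E=V\times_{V'}L$ is an extension of $L$ by $N$. Over $U$, the complement of $\PP(N)$ is $A$ in $\PP(E)$, and it is $N$ in $\PP(N\oplus L)$. Now apply Lemma \ref{lem:lin}.
\end{proof}

\begin{lemma}\label{lem:rigid}
If $Y$ is Moishezon, or is not uniruled, then $X\approx Y$ implies $X\sim Y$.
\end{lemma}
\begin{proof}
If $N\neq0$, then $\PP(E)$ and $\PP(N\oplus L)$ are uniruled. If $N=0$, they are both equal to $Z$. If one of them is Moishezon, then so is $Z$, and we may replace $Z$ by a projective modification. The bundles are then algebraic, so both spaces are birational to $Z\times\PP^{\operatorname{rk}N}$.
\end{proof}

\section{The motivic volume}\label{sec:vol}
\subsection{Toroidal models}
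Let $U$ be a smooth $K$-space of pure dimension $n$. In this subsection, $\Delta$ and $t$ denote the disc and the coordinate at its level. A \emph{toroidal model} of $U$ is a compactification $\cX$, proper over $\Delta$, such that $U\subset\cX$ is a toroidal embedding without self-intersection \cite{KKMS}. It is an \emph{snc model} if $\cX$ is a manifold, so that $D=\cX\setminus U$ has strict normal crossings. Such models exist by resolution of singularities.

Let $O$ be an open stratum contained in $\cX_0$. Let $M_O$ be the lattice of Cartier divisors supported on $D$ near $O$, and let $\sigma_O\subset\operatorname{Hom}(M_O,\R)$ be the associated cone. For $x\in O$, let $G_x$ be the group of germs of meromorphic functions at $x$ that are invertible on $U$. It is an extension of $M_O$ by $\cO_{\cX,x}^\times$. We set
\begin{align*}
T_O&=\{(x,\theta)\mid x\in O,\ \theta\in\operatorname{Hom}(G_x,\C^\times),\ \theta(t)=1,\ \theta(u)=u(x)\text{ for units }u\},\\
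\Pi_O&=\{w\in\operatorname{relint}(\sigma_O)\mid w(t)=1\}.
\end{align*}
If $D_1,\dots,D_r$ is a basis of $M_O$, then $T_O$ is a submanifold of dimension $n$ in the total space of $\bigoplus_i\cO(D_i)|_O$. These line bundles extend to coherent sheaves on $\cX$, which makes $T_O$ a $\C$-space.

Put $\varepsilon(\Pi)=(-1)^{\dim\Pi}$ for a bounded relatively open polyhedron $\Pi$, and $\varepsilon(\Pi)=0$ for an unbounded one that contains no line. This is the compactly supported Euler characteristic of the intersection of $\Pi$ with a large closed box. It is therefore additive under subdivision, and it is clearly multiplicative. For $d\geq n$, define
\begin{equation}\label{eq:toroidal}
v_d(\cX)=\sum_{O\subset\cX_0}\varepsilon(\Pi_O)\,[T_O]_d\quad\in\Gro^{\lin}(\An_\C).
\end{equation}

For an snc model this is explicit. Let $D_i$, $i\in I$, be the components of $D$, and let $I_v\subset I$ index those contained in $\cX_0$. For $\emptyset\neq J\subset I_v$, let $D_J^o$ be the set of points lying on exactly the components in $J$. Locally along $D_J^o$ we have $t=c\prod_{j\in J}z_j^{m_j}$, where $c$ is a unit and $z_j$ is an equation of $D_j$. Let $T_J$ be the space of points $x\in D_J^o$ together with non-zero normal vectors $u_j\in\cO(D_j)_x$, $j\in J$, such that
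\begin{equation}\label{eq:lead}
c(x)\prod_{j\in J}dz_j(u_j)^{m_j}=1.
\end{equation}
A stratum on a horizontal component of $D$ has unbounded $\Pi_O$. Hence
\begin{equation}\label{eq:snc}
v_d(\cX)=\sum_{\emptyset\neq J\subset I_v}(-1)^{|J|-1}[T_J]_d.
\end{equation}

\begin{lemma}\label{lem:toric}
The class $v_d(\cX)$ is invariant under toroidal modifications and under normalized base change $t=s^m$. If $\cX$ and $\cY$ are toroidal models of $U$ and $V$, then the normalization of $\cX\times_\Delta\cY$ is a toroidal model of $U\times_\Delta V$, and its class in degree $d+e$ is $v_d(\cX)v_e(\cY)$.
\end{lemma}
\begin{proof}
Consider the set $\bigsqcup_O T_O\times\Pi_O$. Locally, $\cX$ is an open subset of an affine toric variety with torus $G$ and cone $\sigma$. After twisting the chart by a root of a unit, we may assume that $t$ is a character of $G$. Over this chart, our set consists of the pairs $(g,w)\in G\times\sigma$ such that
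\[
t(g)=1,\qquad w(t)=1,\qquad g\cdot x_w\text{ lies in the chart}.
\]
Here $x_w$ is the distinguished point of the face whose interior contains $w$. The corresponding point of $T_O$ has $x=g\cdot x_w$, and $\theta$ evaluates characters at $g$.

This description does not change when $\sigma$ is subdivided. So the strata $O'$ above $O$ in a toroidal modification satisfy $T_{O'}\cong T_O$, and their polyhedra partition $\Pi_O$.

The normalized fiber product of two charts is described in the same way by the possibly disconnected group $\{(g,g')\mid t(g)=t(g')\}$ and the cone $\{(w,w')\mid w(t)=w'(t)\}$. Thus it is toroidal. It has no self-intersection, since the boundary branches through a point are distinguished by the orders along them of the boundary divisors of $\cX$ and $\cY$. The strata $O''$ above $O\times O'$ satisfy
\[
\Pi_{O''}=\Pi_O\times\Pi_{O'},\qquad \bigsqcup T_{O''}\cong T_O\times T_{O'}.
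\]
For the base change, take for $\cY$ the disc with coordinate $s$. Then $T_{O'}=\mu_m$, and the condition $\theta(s)=1$ selects one copy of $T_O$.

All these bijections are induced by morphisms of models and monomial maps of line bundles, so they are isomorphisms of $\C$-spaces. The lemma now follows from the properties of $\varepsilon$.
\end{proof}

The next computation is the place where the linearization relations are needed.

\begin{lemma}\label{lem:blowup}
Let $\cX$ be an snc model, and let $Z\subset D$ be a connected closed submanifold that has normal crossings with $D$. The blow-up $\cX'$ of $\cX$ along $Z$ satisfies $v_d(\cX')=v_d(\cX)$.
\end{lemma}
\begin{proof}
Only points above $Z$ matter. Formula \eqref{eq:snc} ignores points on horizontal components. If $Z\not\subset\cX_0$, then both $Z$ and the exceptional divisor lie on such components, and there is nothing to prove.

Assume that $Z\subset\cX_0$. Put $A=\{i\in I\mid Z\subset D_i\}$ and $A_v=A\cap I_v$, so that $A_v\neq\emptyset$. The normal bundle $V$ of $Z$ fits into an exact sequence
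\[
0\to N\to V\to\bigoplus_{a\in A}\cO(D_a)|_Z\to0,\qquad v\mapsto(v_a)_{a\in A}.
\]
For $B\subset I\setminus A$, let $Z_B$ be the set of points of $Z$ that lie on exactly the components in $A\cup B$. We compare the contributions above $Z_B$. If $B\not\subset I_v$, both vanish, so assume that $B\subset I_v$.

Let $Q$ be the space of points $x\in Z_B$ with non-zero vectors $u_i\in\cO(D_i)_x$, $i\in A\cup B$, that satisfy \eqref{eq:lead} for $J=A_v\cup B$. The contribution of $Z_B$ to $v_d(\cX)$ is
\begin{equation}\label{eq:old}
(-1)^{|A|+|B|-1}[Q]_d\ \text{ if }A=A_v,\qquad 0\ \text{ otherwise.}
\end{equation}

A point of the exceptional divisor, together with a non-zero normal vector, is a non-zero vector $v\in V$. It lies on the strict transform of $D_a$ if and only if $v_a=0$. Fix $C\subset A_v$, and consider the stratum where $v_a=0$ exactly for $a\in C$. For $a\in C$, tensoring with $v$ identifies normal vectors to the strict transform of $D_a$ with vectors $u_a\in\cO(D_a)_x$. For $a\in A\setminus C$, put $u_a=v_a$. With these identifications, condition \eqref{eq:lead} on $\cX'$ becomes the condition that defines $Q$. So the space attached to this stratum is
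\[
T(C)=\{(q,v)\in Q\times_ZV\mid v\neq0,\ v_a=0\ (a\in C),\ v_a=u_a\ (a\in A\setminus C)\},
\]
and it occurs in \eqref{eq:snc} with sign $(-1)^{|C|+|B|}$.

Let $N_Q$ be the pull-back of $N$ to $Q$. If $C\neq A$, the condition $v\neq0$ is automatic, and Lemma \ref{lem:affine} gives $[T(C)]_d=[N_Q]_d$. The case $C=A$ occurs only if $A=A_v$, and then $[T(A)]_d=[N_Q]_d-[Q]_d$. Since $\sum_{C\subset A_v}(-1)^{|C|}=0$, the terms $[N_Q]_d$ cancel. What remains is \eqref{eq:old}.
\end{proof}

\subsection{Construction of the motivic volume}
We use weak factorization for complex analytic germs in the following form. Any two snc models of $U$ of the same level are connected by finitely many blow-ups as in Lemma \ref{lem:blowup} and their inverses, passing through snc models of $U$. This is \cite[Theorem 1.6.1]{AT}, after dominating the two models by a common blow-up with the help of Chow's lemma; compare \cite[Theorem 0.3.1 and Lemma 1.3.1]{AKMW}.

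\begin{theorem}\label{thm:vol}
There is a unique morphism of graded rings
\[
\Vol\colon\Gro(\An_K)\to\Gro^{\lin}(\An_\C)
\]
such that $\Vol([U]_d)=v_d(\cX)$ for every toroidal model $\cX$ of a smooth $K$-space $U$ and every $d\geq\dim U$. It maps $\tau$ to $\tau$. If $\cX$ is smooth and proper over a disc, then $\Vol([\cX_K]_d)=[\cX_0]_d$.
\end{theorem}
\begin{proof}
Fix a level. Every toroidal model has a toroidal modification that is an snc model \cite[Chapter II]{KKMS}. By Lemmas \ref{lem:toric} and \ref{lem:blowup} and weak factorization, $v_d(\cX)$ depends only on $U$. We denote it by $v_d(U)$, and we extend it additively to smooth spaces with components of different dimensions.

Let $C\subset U$ be a smooth nowhere dense closed subspace of pure dimension. Choose an snc model $\cX$ of $U$ in which the closure $\cC$ of $C$ is smooth and transverse to the strata of $D$. Then $\cC$ is an snc model of $C$. The blow-up of $\cX$ along $\cC$ is an snc model of $U\setminus C$, in which the exceptional divisor is horizontal. In each space $T_J$, the part above $\cC$ is the corresponding space for $C$, and its complement is the corresponding space for $U\setminus C$. Hence
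\begin{equation}\label{eq:add}
v_d(U)=v_d(C)+v_d(U\setminus C).
\end{equation}

An arbitrary $K$-space has a finite filtration by closed subspaces with smooth successive differences. Define its volume as the sum of $v_d$ over these differences. On a smooth space this agrees with $v_d$, as one sees by removing one closed stratum at a time and applying \eqref{eq:add}. Any two such stratifications have a common refinement. So the sum is independent of the filtration and satisfies the scissor relations.

By Lemma \ref{lem:toric}, the resulting map is multiplicative and compatible with changes of level. It is unique because the classes of smooth spaces generate the source. Finally, a smooth and proper $\cX$ is an snc model for which \eqref{eq:snc} equals $[\cX_0]_d$. The case $\cX=\Delta$ shows that $\Vol(\tau)=\tau$.
\end{proof}

\begin{remark}
Suppose that $\cX$ is algebraic and strictly semi-stable. Then $T_J$ is a Zariski locally trivial $\mathbb{G}_m^{|J|-1}$-torsor over $D_J^o$, and \eqref{eq:snc} becomes the formula of \cite[Theorem 3.3.2]{NO}. In general one cannot replace $T_J$ by a product; see Example \ref{ex:twist}.
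\end{remark}

The volume also respects linearizations in the generic fiber.

\begin{lemma}\label{lem:source}
Let $\cZ$ be proper over a disc, with $\cZ_K$ smooth. Let $0\to N\to E\to\cO\to0$ be a complex of coherent sheaves on $\cZ$ whose restriction to $\cZ_K$ is an exact sequence of vector bundles. Then
\[
\Vol([\PP(E)_K]_d)=\Vol([\PP(N\oplus\cO)_K]_d).
\]
\end{lemma}
\begin{proof}
Modify the special fiber so that $\cZ$ is an snc model of $\cZ_K$, the sheaf $E$ is locally free modulo torsion, and the image $L$ of $E$ in $\cO$ is invertible. Replace $E$ by its torsion-free quotient, and $N$ by the kernel of $E\to L$. This does not change the two $K$-spaces.

Now $\PP(E)$ and $\PP(N\oplus L)$ are snc models. Their spaces $T_J$ are the pull-backs of these projective bundles to the spaces $T_J$ of $\cZ$. We conclude by Lemma \ref{lem:lin}.
\end{proof}

\subsection{Optimality of the target}
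Let $e\in\operatorname{Ext}^1(L,N)$ be the class of an extension \eqref{eq:ext} on a compact manifold $Z$. The class $te$ defines an extension $\mathcal{E}$ on $Z\times\Delta$. The family $\PP(\mathcal{E})\to\Delta$ is smooth and proper, and its special fiber is $\PP(N\oplus L)$. Multiplication by $t$ on $N$ gives an isomorphism of $K$-spaces
\begin{equation}\label{eq:jump}
(\PP(E)\times\Delta)_K\cong\PP(\mathcal{E})_K.
\end{equation}

\begin{prop}\label{prop:optimal}
Let $\varphi\colon\Gro(\An_K)\to M$ and $\psi\colon\Gro(\An_\C)\to M$ be group morphisms such that $\varphi([\cX_K]_d)=\psi([\cX_0]_d)$ for all smooth and proper families $\cX$. Then $\psi$ factors through $\Gro^{\lin}(\An_\C)$.
\end{prop}
\begin{proof}
By \eqref{eq:jump}, $\psi$ takes the same value on $[\PP(E)]_d$ and $[\PP(N\oplus L)]_d$ when $Z$ is a manifold. These relations suffice by Lemma \ref{lem:lin}.
\end{proof}

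\section{Applications to specialization problems}\label{sec:app}
\subsection{Families over a disc}
For $\cX$ proper over a disc, of relative dimension $n$, let $\Vol_{\lin}(\cX)\in\Z[\Lin]$ be the class of $\Vol([\cX_K]_n)$ modulo $\tau$. Since $\Vol(\tau)=\tau$, it is invariant under bimeromorphic maps over the disc.

\begin{theorem}\label{thm:disc}
Let $\cX$ and $\cY$ be smooth and proper over a disc $\Delta$, with connected fibers. If $\Vol_{\lin}(\cX)=\Vol_{\lin}(\cY)$, then $\cX_0\approx\cY_0$. In particular, this holds if $\cX$ and $\cY$ are bimeromorphic over $\Delta$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:vol}, the two volumes are the classes of $\cX_0$ and $\cY_0$. These are basis elements of the free abelian group $\Z[\Lin]$.
\end{proof}

\begin{prop}\label{prop:finest}
Let $\equiv$ be an equivalence relation on compact connected K\"ahler manifolds that is implied by $\sim$. Assume that $\cX_0\equiv\cY_0$ whenever $\cX$ and $\cY$ are smooth and proper families of K\"ahler manifolds over a disc with $\cX_K\cong\cY_K$. Then $X\approx Y$ implies $X\equiv Y$.
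\end{prop}
\begin{proof}
Suppose that $\PP(E)$ or $\PP(N\oplus L)$ is bimeromorphic to a K\"ahler manifold. Then so is its image $Z$, by \cite{Va}, and we may replace $Z$ by a K\"ahler modification. Both families in \eqref{eq:jump} then have K\"ahler fibers, so $\PP(E)\equiv\PP(N\oplus L)$. Apply this to each step of a chain from $X$ to $Y$.
\end{proof}

\subsection{Specialization of bimeromorphic types}
Call a proper morphism $W\to T$ \emph{tamed} if $W$ carries a closed real $C^\infty$ two-form $\omega$ such that $\omega(v,iv)>0$ for all non-zero Zariski tangent vectors $v$ to the fibers. Call it \emph{admissible} if $W$ is the image of a tamed family under a surjective morphism over $T$.

A smooth and proper morphism is tamed near each K\"ahler fiber: pull back a K\"ahler form by a $C^\infty$ retraction onto that fiber. Proper algebraic morphisms are locally admissible, by Chow's lemma.

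\begin{theorem}\label{thm:spec}
Let $S$ be a complex space, and let $\cX\to S$ and $\cY\to S$ be smooth and proper with connected fibers. Assume that all the fibers are K\"ahler or, more generally, that both morphisms are admissible locally on $S$. Then
\[
S_{\approx}=\{s\in S\mid\cX_s\approx\cY_s\}
\]
is, locally on $S$, a countable union of closed analytic subsets.
\end{theorem}

To apply Theorem \ref{thm:disc}, we must spread a chain of linearizations out over a parameter space that is proper over $S$.

Fix a small compact neighborhood $Q$ of a point of $S$. A \emph{base} is an irreducible space $T$ that is proper over a neighborhood of $Q$. We shrink this neighborhood and pass to irreducible components whenever necessary, and we only consider points above $Q$. The symbol $T^o$ denotes a dense Zariski open subset. An \emph{arc in $(T,T^o)$} is a map $\Delta\to T$ that sends $\Delta\setminus\{0\}$ into $T^o$. Every point of $T$ is the origin of such an arc.

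Admissible families over bases are stable under base change, fiber products, closed subspaces and images. They are stable under blow-ups and projectivizations of coherent sheaves: add to $\omega$ a small multiple of the curvature form of a relatively ample line bundle. By Chow's lemma, they are then stable under meromorphic images.

\begin{lemma}\label{lem:cycles}
Let $W\to T$ be admissible. There are countably many bases $T_i\to T$ and closed subspaces $V_i\subset W\times_TT_i$ such that every subvariety of a fiber $W_y$ is the fiber of some $V_i$ at a point above $y$.
\end{lemma}
\begin{proof}
By taking images, we reduce to the tamed case. The form $\omega^k$ is positive on every complex $k$-plane tangent to a fiber. By compactness, the volume of a $k$-cycle in a fiber is at most a constant times its integral of $\omega^k$. This integral is locally constant on the relative cycle space \cite{Ba}, because $\omega$ is closed. By Bishop's compactness theorem, the irreducible components of that space are proper over $T$; see \cite{Fu}. There are countably many of them, and we take them as the $T_i$.
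\end{proof}

We also use the standard consequences of generic flatness and of Grauert's direct image and base change theorems \cite{BS}. Over some $T^o$, blow-ups, images of meromorphic maps and higher direct images of coherent sheaves commute with passage to the fibers. Each property that we impose below holds for all the fibers over some $T^o$, or for none of them. We can repeat a construction over the components of $T\setminus T^o$. By induction on $\dim T$, every point of $T$ then lies in the good open subset of one of finitely many bases. We refer to this procedure as \emph{stratifying}.

Say that $X'$ is \emph{one step} from $X$ if $X\sim\PP(E)$ and $X'\sim\PP(E')$, where $E$ and $E'$ are two extensions of the same line bundle $L$ by the same vector bundle $N\neq0$ on a compact connected manifold $Z$ of positive dimension. Such steps generate $\approx$ on $\Bim$.

\begin{prop}\label{prop:step}
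Let $W\to T$ be admissible. There are countably many bases $T_i\to T$, open subsets $T_i^o$ and admissible families $W_i\to T_i$ with the following properties.
\begin{enumerate}
\item Along every arc in $(T_i,T_i^o)$, the pull-backs of $W$ and $W_i$ have the same $\Vol_{\lin}$.
\item If $W_y$ is irreducible and $X'$ is one step from $W_y$, then $X'$ is bimeromorphic to the fiber of some $W_i$ at a point of $T_i^o$ above $y$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider a step $(Z,N,L,E,E')$ from $W_y$. Twisting by $L^{-1}$, we may assume that $L=\cO$.

We may also assume that $H^0(Z,N)=0$. Indeed, blow up a point of $Z$, with exceptional divisor $F$. For large $m$ we have $H^0(N(-mF))=0$. The map $H^1(N(-mF))\to H^1(N)$ is surjective, because $N|_{mF}$ is filtered by sums of sheaves $\cO_F(j)$ with $j\geq0$. Lifting the two extension classes changes $\PP(E)$ and $\PP(E')$ only bimeromorphically.

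We now encode $(Z,N,E)$ by the following finite list of subvarieties and integers.
\begin{itemize}
\item The closure $R\subset W_y\times W_y$ of the set of pairs of general points with the same image in $Z$. The meromorphic map $w\mapsto R_w$ from $W_y$ to its cycle space has an image $Z_0$ that is bimeromorphic to $Z$.
\item The centers of a sequence of blow-ups of $Z_0$ whose result is a manifold dominating $Z$. We replace $Z$ by this manifold and pull back the bundles.
\item The centers of a sequence of blow-ups $\widetilde W\to W_y$ with $\widetilde W$ a manifold dominating $\PP(E)$, and the graph of the resulting map $p\colon\widetilde W\to Z$.
\item The components and the multiplicities of the pull-back $H$ of the divisor $\PP(N)$ to $\widetilde W$.
\end{itemize}
From this list we recover $E^\vee=p_*\cO(H)$. The canonical section of $\cO(H)$ gives the surjection $E\to\cO$, and the evaluation map gives $\widetilde W\to\PP(E)$.

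Apply Lemma \ref{lem:cycles} to each subvariety of the list in turn, stratifying after each construction. All the ambient families that occur are admissible. We obtain countably many bases $T'\to T$ that carry families of such lists, and every list for $W_y$ occurs at a point of some $T'^o$ above $y$.

We keep only those $T'$ for which the following conditions hold over $T'^o$. The family $q\colon\cZ\to T'$ of the spaces $Z$ is smooth with connected fibers. The recipe above yields an exact sequence of vector bundles $0\to N\to E\to\cO\to0$, together with fiberwise bimeromorphic maps from $W$ to $\PP(E)$. On the fibers, $H^0(N)=0$. The sheaf $R^1q_*N$ is locally free and commutes with base change. By construction, $N$ and $E$ are restrictions of coherent sheaves on $\cZ$.

It remains to parametrize $E'$. Let $T''^o$ be the total space of the vector bundle $R^1q_*N$ over $T'^o$. Compactify it by projectivizing a coherent sheaf on $T'$. After a blow-up, we get a base $T''$ in which the complement of $T''^o$ is the support of a Cartier divisor $D$. Let $q''\colon\cZ''\to T''$ be the main component of the base change of $\cZ$, and let $N''$ be the pull-back of $N$ modulo torsion.

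The tautological class is a section of $R^1q''_*N''$ that is meromorphic along $D$. By compactness, it is a holomorphic section of $R^1q''_*N''(mD)$ for some $m$. Moreover $q''_*N''(mD)=0$, since $N''$ is torsion-free and has no sections on the general fiber. By the Leray spectral sequence, the tautological class therefore comes from $H^1(\cZ'',N''(mD))$. Let $E''$ be the corresponding extension of $\cO$ by $N''(mD)$.

We take the $T''$ as the bases $T_i$, with $W_i=\PP(E'')$. Property (2) holds because every class in $H^1(Z,N)$ is a point of $T''^o$. Along an arc in $(T'',T''^o)$, the horizontal part of $W$ is bimeromorphic to $\PP(E)$. By Lemma \ref{lem:source}, both $\PP(E)$ and $\PP(E'')$ have the same volume as $\PP(N\oplus\cO)$. This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
Start with $\cX$ over the irreducible components of a neighborhood of $Q$, and apply Proposition \ref{prop:step} repeatedly. At each stage, shrink the new open subsets so that they map into the previous ones. To each family $W\to T$ obtained after finitely many stages, apply Lemma \ref{lem:cycles} for $W\times_S\cY$ and stratify. Keep those bases over whose open subset the subvarieties are graphs of bimeromorphic maps between the fibers of $W$ and $\cY$.

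This produces countably many pairs $(T_j,T_j^o)$. By property (2), the images of the $T_j^o$ cover $S_\approx\cap Q$. By property (1) and bimeromorphic invariance, the pull-backs of $\cX$ and $\cY$ along any arc in $(T_j,T_j^o)$ have the same $\Vol_{\lin}$. Theorem \ref{thm:disc} then shows that the image of all of $T_j$ lies in $S_\approx$. This image is a closed analytic subset of a neighborhood of $Q$, because $T_j$ is proper. So the theorem holds on the interior of $Q$.
\end{proof}

\begin{cor}\label{cor:spec}
Keep the assumptions of Theorem \ref{thm:spec}.
\begin{enumerate}
\item If each $\cY_s$ is Moishezon or not uniruled, then $\{s\in S\mid\cX_s\sim\cY_s\}$ is locally a countable union of closed analytic subsets.
\item Assume that $S$ is a connected manifold and that $\cX_s\approx\cY_s$ for all $s$ in a non-meager subset. Then $\cX_s\approx\cY_s$ for all $s$. In particular, $\cX_s\sim\cY_s$ whenever $\cY_s$ is Moishezon.
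\end{enumerate}
\end{cor}
\begin{proof}
Part (1) follows from Lemma \ref{lem:rigid}. For (2), consider a connected open subset on which $S_\approx$ is a countable union of closed analytic subsets. By Baire's theorem, $S_\approx$ is either meager there or everything. The connectedness of $S$ gives $S_\approx=S$, and we apply Lemma \ref{lem:rigid} again.
\end{proof}

We do not know whether Theorem \ref{thm:spec} remains true if one only assumes that each fiber is bimeromorphic to a K\"ahler manifold.

\subsection{Examples}
Let $A$ be a complex torus of dimension at least two that contains no divisor; a very general torus has this property. Since $A$ contains no rational curve, a bimeromorphic map between $\PP^1$-bundles over $A$ lies over an automorphism of $A$. It is an isomorphism away from a proper analytic subset of $A$, which has codimension at least two.

\begin{example}\label{ex:torus}
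Let $E$ be a non-split extension of $\cO_A$ by $\cO_A$. By \eqref{eq:jump}, the K\"ahler manifolds $A\times\PP^1$ and $\PP(E)$ are the special fibers of two smooth families with isomorphic generic fibers.

They are not bimeromorphic. Otherwise $\PP(E)$ would have a second meromorphic section, that is, an invertible subsheaf $M\subset E$ with a non-zero map to the quotient $\cO_A$. This map is an isomorphism because $A$ has no divisors, so it splits the extension.
\end{example}

\begin{example}\label{ex:twist}
Let $M$ be a non-trivial line bundle on $A$, and put $X=\PP(M\oplus\cO)$. We claim that $X\not\approx A\times\PP^1$.

For a manifold bimeromorphic to a $\PP^1$-bundle over $A$, every step takes place over a bimeromorphic model of $A$ and has $N$ of rank one. Two different line subbundles of a rank two bundle split it outside codimension two in $A$. So the triviality of $N\otimes L^{-1}$ outside codimension two does not depend on the presentation, and it is preserved by every step. It holds for $A\times\PP^1$, and it fails for $X$ by Hartogs' theorem. This proves the claim.

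Now blow up the section $\PP(\cO)$ of the special fiber in $X\times\Delta$. The new special fiber consists of two copies of $X$ meeting along $A$. Formula \eqref{eq:snc} gives $2X-X=X$ in $\Z[\Lin]$, as it must. With products in place of the spaces $T_J$, it would give $2X-(A\times\PP^1)$, which is different.
\end{example}

\begin{example}\label{ex:hopf}
Fix $\alpha$ with $0<|\alpha|<1$. For $t\in\C$, let $\cX_t$ be the quotient of $\C^2\setminus\{0\}$ by the contraction $(z,w)\mapsto(\alpha z+tw,\alpha w)$. These Hopf surfaces form a smooth and proper family, and $\cX_t\cong\cX_1$ for $t\neq0$.

The surface $\cX_0$ has algebraic dimension one, and $\cX_1$ has algebraic dimension zero \cite{Ko}. Neither contains a rational curve, so $\cX_0\not\approx\cX_1$ by Lemma \ref{lem:rigid}. For $\cY=\cX_1\times\C$ we get $S_\approx=\C\setminus\{0\}$. Thus Theorem \ref{thm:spec} fails for arbitrary families of compact complex manifolds.
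\end{example}

\end{document}
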